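\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{hypothesis}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\tn}{\mathbf{t}}
\newcommand{\tw}{\tilde\omega}

\title{Uniqueness and shape sensitivity for planar contact problems\\ with Coulomb friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article concerns a two-dimensional linear elastic body in unilateral contact with a rigid foundation, under the local Coulomb law. We prove that the static problem has exactly one solution of finite energy when the friction coefficient is below a threshold which depends only on the geometry and the material. The loads may be arbitrarily large, the material may be anisotropic and heterogeneous, and nothing is assumed about the contact, sticking or sliding sets. The same threshold applies to the penalty formulation for every value of the penalty parameter, and the solution is a Lipschitz function of the loads and the gap, uniformly in that parameter. The proof is an energy estimate weighted by a holomorphic function, whose argument solves a nonlocal Burgers equation. Shape sensitivity results for Coulomb friction are then deduced.
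\end{abstract}

\section{Introduction}

Optimizing the shape of a structure presupposes that each shape determines a mechanical state. For elastic bodies in contact with Coulomb friction, which is the basic model of dry friction, this property has been missing. Shape sensitivity analysis has therefore been carried out on substitutes: discretized problems \cite{BHKO}, regularized laws \cite{MAJ}, or the Tresca model, in which the friction bound is prescribed \cite{SZ}. In particular, Chaudet-Dumas and Deteix \cite{CD} obtained shape derivatives for the penalty formulation of the Tresca problem, and allowed a variable bound with a view to approximating a regularized Coulomb law.

This article deals with the Coulomb law itself. The static Signorini--Coulomb problem was formulated by Duvaut and Lions \cite{DL} in 1972. Existence for small friction coefficients goes back to Ne\v{c}as, Jaru\v{s}ek and Haslinger \cite{NJH}; see also \cite{EJK}. In two dimensions, Ballard and Iurlano \cite{BI2} removed the smallness condition for isotropic materials. Hild \cite{Hild} showed that uniqueness can fail for large coefficients. Whether it holds for small ones was left open by the existence theory; see the discussion in \cite{BI1}.

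Three kinds of partial answers are known. The first is to modify the problem. Uniqueness for small friction holds for nonlocal laws \cite{Cocu}, for normal compliance laws \cite{KMS} and for finite element approximations \cite{Has}, but the bounds on the coefficient degenerate as the original problem is approached. The second is the criterion of Renard \cite{Ren}: a solution whose tangential displacement satisfies an additional hypothesis is unique if the coefficient is small in terms of that solution. The third concerns model problems on a half-plane, notably steady sliding, where the direction of friction is known in advance \cite{BJ,BI1}.

In this paper we prove uniqueness in two dimensions for small friction, with no hypothesis on the solutions (Theorem~\ref{main}). Let us describe the difficulty. Denote by $S,W,Q,P$ the differences between the tangential displacements, normal displacements, friction forces and pressures of two solutions. Formally,
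\begin{equation}\label{cone}
WP\ge 0,\qquad SQ\ge-\F\,|S|\,|P|,
\end{equation}
where $\F$ is the friction coefficient. The energy of the difference is thus at most $\int\F|S||P|$. This integral cannot be absorbed, because the $H^{-1/2}$ norm of $P$ does not control that of $|P|$. Instead of estimating it, we cancel it with a test function built from a solution of an adjoint problem. In the plane, that solution is described by one holomorphic function, whose argument obeys a scalar maximum principle. The real part of the function is then a positive weight, and the same scalar equation gives the Hardy inequality which controls the remaining terms.

Some ingredients are classical. Testing against a positive adjoint solution is a standard device for scalar equations with drift. Holomorphic functions with prescribed argument are the basis of Carleman's method for singular integral equations, the type of equation met in steady sliding \cite{BI1}, and their integrability follows from an argument found in \cite{Zyg}. Our existence proof is the usual penalty argument, and the differentiation in Section~\ref{sec:pen} follows the scheme of \cite{CD}. The new part is the weighted estimate of Sections~\ref{sec:weight} and~\ref{sec:energy}.

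The paper has four further sections. Section 2 states the problem and its penalty formulation. Section 3 proves existence, uniqueness and stability. Section 4 contains the consequences for shape optimization, and Section 5 discusses the scope of the results.

\section{Problem formulation}

\subsection{Geometrical setting}

The body $\Omega\subset\R^2$ is a bounded connected Lipschitz domain. The clamped boundary $\Gamma_D$ and the potential contact zone $\Gamma_C$ are disjoint nonempty compact subsets of $\partial\Omega$. Each is a finite union of nondegenerate arcs or closed curves. The rest of the boundary is $\Gamma_N$. We assume that $\partial\Omega$ is of class $C^\infty$ in a neighbourhood of $\Gamma_C$.

The contact conditions are written in a smooth orthonormal frame $(\tn,\nn)$ defined near $\Gamma_C$. The vector $\nn$ may be the outward normal to the body or, as in \cite{CD}, the inward normal to a smooth foundation. We write $v_\tn=v\cdot\tn$ and $v_\nn=v\cdot\nn$.

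\subsection{Notations and function spaces}

Let $X=\{v\in H^1(\Omega)^2: v=0\text{ on }\Gamma_D\}$. The norm of $W^{1,s}(\Omega)$ is $\|\cdot\|_{1,s}$, and $s'=s/(s-1)$. For $L\in X^*$ and $r>2$ we set
\[
\|L\|_{-1,r}=\sup\{L(v): v\in X,\ \|v\|_{1,r'}\le1\}\in[0,\infty].
\]
The positive part of a real number $x$ is $x_+$, and $T_c(x)=\max(-c,\min(x,c))$ is its projection onto $[-c,c]$. Unless stated otherwise, the constants $c,C>0$ depend only on $\Omega$, $\Gamma_D$, $\Gamma_C$, the frame and the elasticity tensor.

\subsection{Mechanical model}

The elasticity tensor $\mathbb C$ is bounded and measurable, has the usual major and minor symmetries, and is uniformly positive definite on symmetric matrices. It is of class $C^\infty$, up to the boundary, in a neighbourhood of $\Gamma_C$. Given $f\in L^2(\Omega)^2$ and $\tau\in L^2(\Gamma_N)^2$, put
\[
a(u,v)=\int_\Omega\mathbb C\,\epsilon(u):\epsilon(v),\qquad L(v)=\int_\Omega f\cdot v+\int_{\Gamma_N}\tau\cdot v,
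\]
where $\epsilon(u)=\frac12(\nabla u+\nabla u^T)$. By Korn's inequality $a$ is coercive on $X$. It defines an isomorphism $A:X\to X^*$. By the Sobolev and trace embeddings, $\|L\|_{-1,r}<\infty$ for $2<r\le4$.

\subsection{Non-penetration and friction conditions}

The gap is a function $g\in H^1(\Gamma_C)$, and the friction coefficient $\F\ge0$ is Lipschitz on $\Gamma_C$. It need not vanish at the ends of $\Gamma_C$. Problem $(\mathcal P_0)$ is to find $u\in X$ and $p,q\in H^{1/2}(\Gamma_C)^*$ such that
\begin{gather}
a(u,v)+\langle p,v_\nn\rangle+\langle q,v_\tn\rangle=L(v)\qquad\forall v\in X,\label{eq}\\
u_\nn\le g\ \text{ on }\Gamma_C,\qquad p\ge0,\qquad\langle p,u_\nn-g\rangle=0,\label{sig}\\
|\langle q,\zeta\rangle|\le\langle p,\F|\zeta|\rangle\quad\forall\zeta\in H^{1/2}(\Gamma_C),\qquad\langle q,u_\tn\rangle=\langle p,\F|u_\tn|\rangle.\label{coul}
\end{gather}
Thus $-p\,\nn-q\,\tn$ is the traction on $\Gamma_C$, and it is determined by $u$. This is the multiplier form of the usual quasi-variational inequality: $u_\nn\le g$, and
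\[
a(u,v-u)+\langle p,\F(|v_\tn|-|u_\tn|)\rangle\ge L(v-u)\quad\text{for all }v\in X\text{ with }v_\nn\le g .
\]
By \eqref{sig} and \eqref{coul}, $p$ and $q$ are finite measures with $|q|\le\F p$. On continuous elements of $H^{1/2}(\Gamma_C)$, the dualities are integrals against these measures.

\subsection{Penalty formulation}

For $\varepsilon>0$, problem $(\mathcal P_\varepsilon)$ consists of \eqref{eq} with
\begin{equation}\label{pen}
p=\varepsilon^{-1}(u_\nn-g)_+,\qquad q=T_{\F p}(\varepsilon^{-1}u_\tn).
\end{equation}
This is the formulation of \cite{CD}, with the prescribed Tresca bound replaced by the Coulomb bound $\F p$. The function $T_c(x)$ is nondecreasing in $x$ and $1$-Lipschitz in $c$. Hence the difference of two states satisfying \eqref{pen} obeys \eqref{cone} pointwise.

\section{Well-posedness}

\subsection{Main result}

\begin{theo}\label{main}
There exist $\F_0>0$, $r\in(2,3)$ and $C>0$, depending only on $\Omega$, $\Gamma_D$, $\Gamma_C$, the frame and $\mathbb C$, such that the following holds whenever $0\le\F\le\F_0$.
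\begin{enumerate}
\item[(i)] For all data $(f,\tau,g)$ and every $\varepsilon\ge0$, problem $(\mathcal P_\varepsilon)$ has exactly one solution $u_\varepsilon\in X$. It belongs to $W^{1,r}(\Omega)^2$.
\item[(ii)] If $\bar u_\varepsilon$ is the solution for the data $(\bar f,\bar\tau,\bar g)$, then for every $\varepsilon\ge0$
\[
\|u_\varepsilon-\bar u_\varepsilon\|_{1,r'}\le C\big(\|f-\bar f\|_{L^2(\Omega)}+\|\tau-\bar\tau\|_{L^2(\Gamma_N)}+\|g-\bar g\|_{H^1(\Gamma_C)}\big).
\]
\item[(iii)] As $\varepsilon\to0$, $u_\varepsilon\to u_0$ strongly in $X$.
\end{enumerate}
\end{theo}

There is a bounded linear lifting $g\mapsto\hat g\in X\cap W^{1,4}(\Omega)^2$ with $\hat g=g\,\nn$ on $\Gamma_C$. Replacing $u$ by $u-\hat g$ and $L$ by $L-A\hat g$ removes the gap. \emph{In the rest of this section $g=0$, and $L$ is a general element of $X^*$.}

\subsection{Regularity and existence}

We first show that every solution has slightly more than finite energy.

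\begin{lemma}\label{reg}
There exist $\F_1\in(0,1]$ and $r\in(2,3)$ such that, if $\F\le\F_1$ and $\varepsilon\ge0$, every solution of $(\mathcal P_\varepsilon)$ satisfies $\|u\|_{1,r}\le C\|L\|_{-1,r}$. The same bound holds for $u=A^{-1}L$.
\end{lemma}

\begin{proof}
The linear case is obtained by setting $p=q=0$ below. Suppose $\|L\|_{-1,r}<\infty$. Testing \eqref{eq} with $u$ gives $\|u\|_X\le C\|L\|_{X^*}$. By the Hahn--Banach theorem, $L(v)=\int_\Omega F_0\cdot v+F_1:\nabla v$, where $F=|F_0|+|F_1|+|u|$ satisfies $\|F\|_{L^r}\le C\|L\|_{-1,r}$.

Let $R$ be small and $\Omega_R=\Omega\cap B(x_0,R)$. Choose $\eta\in C_c^\infty(B(x_0,2R))$ with $0\le\eta\le1$, $\eta=1$ on $B(x_0,R)$ and $|\nabla\eta|\le C/R$. We define a field $w$ in three cases.
\begin{itemize}
\item If $x_0\in\Gamma_D$, then $w=0$.
\item If $x_0\in\Gamma_C$, then $w=c_1\tn+c_2\nn$, where $c_1,c_2$ are the means of $u_\tn,u_\nn$ on $\Gamma_C$ with weight $\eta^2$.
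\item If $x_0\in\Omega$ and $B(x_0,2R)$ does not meet $\Gamma_D\cup\Gamma_C$, then $w$ is the mean of $u$ on $\Omega_{2R}$.
\end{itemize}
Put $v=u-w$, $M=\|\nabla u\|_{L^2(\Omega_{2R})}$ and $m=R^{-1}\|v\|_{L^2(\Omega_{2R})}+\|F\|_{L^2(\Omega_{2R})}$. In the first two cases, $B(x_0,R)$ contains a piece of $\Gamma_D$, respectively $\Gamma_C$, of length at least $cR$. So in all cases the Sobolev--Poincar\'e inequality gives, for a fixed $\kappa\ge2$,
\begin{equation}\label{poinc}
m\le CR^{-1/2}\|\nabla u\|_{L^{4/3}(\Omega_{\kappa R})}+C\|F\|_{L^2(\Omega_{\kappa R})}.
\end{equation}
We have $\eta v\in X$ and $|\nabla w|\le C(|u|+|v|)$. Therefore
\[
a(\eta v,\eta v)\le a(u,\eta^2v)+Cm(M+m),\qquad L(\eta^2v)\le Cm(M+m).
\]

Test \eqref{eq} with $\eta^2v$. Contact terms occur only in the second case. There, $\langle p,\eta^2v_\nn\rangle\ge0$. For $\varepsilon=0$ this holds because $c_2\le0$ and $\langle p,\eta^2u_\nn\rangle=0$. For $\varepsilon>0$ it holds because $p\,v_\nn\ge\varepsilon^{-1}(c_2)_+v_\nn$ and $\int_{\Gamma_C}\eta^2v_\nn=0$. Moreover, with $\zeta=\eta^2|v_\tn|$,
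\[
|\langle q,\eta^2v_\tn\rangle|\le\F_1\langle p,\zeta\rangle=\F_1\big(L(\zeta\nn)-a(u,\zeta\nn)\big)\le C\F_1(M+m)^2 .
\]
By coercivity of $a$, for every $\delta\in(0,1)$,
\begin{equation}\label{cacc}
\|\nabla u\|^2_{L^2(\Omega_R)}\le C(\F_1+\delta)M^2+C\delta^{-1}m^2 .
\end{equation}

Extend $h=|\nabla u|$ and $F$ by zero. Any small disc meeting $\Omega$ lies in a disc of one of the three types which is at most six times larger. Combining \eqref{poinc} and \eqref{cacc}, and covering a given disc by a bounded number of smaller ones, we obtain for all small discs $B_R\subset\R^2$
\[
\fint_{B_R}h^2\le C(\F_1+\delta)\fint_{B_{2R}}h^2+C_\delta\Big(\fint_{B_{2R}}h^{4/3}\Big)^{3/2}+C_\delta\fint_{B_{2R}}F^2 .
\]
We use the Gehring--Giaquinta--Modica lemma \cite[Chapter V, Proposition 1.1]{Gia}. It states that if the first coefficient on the right is below an absolute constant, then such inequalities imply $\|h\|_{L^r}\le C(\|h\|_{L^2}+\|F\|_{L^r})$ for all $r>2$ close enough to $2$, in terms of $C_\delta$. It remains to fix $\delta$ and $\F_1$ small.
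\end{proof}

From now on $r$ is fixed and $\F\le\F_1$. Since $a$ is symmetric, the linear case of the lemma gives by duality
\begin{equation}\label{dual}
\|A^{-1}\ell\|_{1,r'}\le C\sup\{\ell(v): v\in X,\ \|v\|_{1,r}\le1\},\qquad\ell\in X^*.
\end{equation}

We say that $L$ is \emph{regular near $\Gamma_C$} if $\|L(\zeta\,\cdot)\|_{-1,r}<\infty$ for some $\zeta\in C_c^\infty(\R^2)$ equal to $1$ near $\Gamma_C$. If $(u,p,q)$ is a solution for such a load, then $(\zeta u,p,q)$ is a solution for the load $v\mapsto L(\zeta v)+a(\zeta u,v)-a(u,\zeta v)$. The last two terms together are bounded by $C_\zeta\int_\Omega(|u||\nabla v|+|\nabla u||v|)$. Lemma~\ref{reg} and \eqref{eq} therefore give
\begin{equation}\label{loc}
\|\zeta u\|_{1,r}+\|p\,\nn+q\,\tn\|_{-1,r}\le C_\zeta\big(\|L(\zeta\,\cdot)\|_{-1,r}+\|u\|_X\big).
\end{equation}

\begin{lemma}\label{exist}
Let $L$ be regular near $\Gamma_C$. Then $(\mathcal P_\varepsilon)$ has a solution for every $\varepsilon\ge0$. Every sequence of solutions with $\varepsilon\searrow0$ has a subsequence converging in $X$ to a solution of $(\mathcal P_0)$.
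\end{lemma}

\begin{proof}
For $\varepsilon>0$, write the problem as $Au+B(u)=L$. The boundary operator $B:X\to X^*$ is continuous and compact, and $\langle B(u),u\rangle\ge0$. The solutions of $u=sA^{-1}(L-B(u))$, $0\le s\le1$, are thus bounded, and Schaefer's fixed point theorem applies.

Let $\varepsilon\to0$. The solutions $u_\varepsilon$ are bounded in $X$ and, by \eqref{loc}, in a H\"older space on $\Gamma_C$. The forces $p_\varepsilon,q_\varepsilon$ are bounded in $H^{1/2}(\Gamma_C)^*$, hence in $L^1$ because $|q_\varepsilon|\le p_\varepsilon$. Along a subsequence, $u_\varepsilon\to u$ weakly in $X$ and uniformly on $\Gamma_C$, and the forces converge weakly both as functionals and as measures. The limits satisfy \eqref{eq}, $p\ge0$ and $|q|\le\F p$.

Since $\int(u_{\varepsilon,\nn})_+=\varepsilon\int p_\varepsilon\to0$, we have $u_\nn\le0$. Next,
\[
0\le\varepsilon\int p_\varepsilon^2=\int p_\varepsilon u_{\varepsilon,\nn}\longrightarrow\int u_\nn\,dp\le0 .
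\]
This gives \eqref{sig} and $\varepsilon\int p_\varepsilon^2\to0$. Integrating $q_\varepsilon u_{\varepsilon,\tn}\ge\F p_\varepsilon|u_{\varepsilon,\tn}|-\varepsilon(\F p_\varepsilon)^2/4$ and passing to the limit gives \eqref{coul}. Finally, testing \eqref{eq} with $u_\varepsilon$ shows that $a(u_\varepsilon,u_\varepsilon)\to a(u,u)$.
\end{proof}

\subsection{Reduction to the boundary}

Let $\Sigma$ be a small open neighbourhood of $\Gamma_C$ in $\partial\Omega$, made of finitely many arcs and closed curves. We identify each component smoothly with an open arc, or with the whole, of its own copy of the unit circle. Let $\T$ be the disjoint union of these circles and $\D$ the union of the corresponding discs. A displacement on $\Sigma$ is identified with the pair $(v_\tn,v_\nn)$. A force is identified through its action on displacements, so that dualities are preserved. Fix $\chi\in C_c^\infty(\Sigma)$ with $\chi=1$ near $\Gamma_C$.

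\begin{notation}
For $1<s<\infty$, $V_s$ is the space of harmonic functions in $W^{1,s}(\D)$, identified with their traces. The trace of any $\zeta\in W^{1,s}(\D)$ belongs to $V_s$, with norm at most $C_s\|\zeta\|_{W^{1,s}(\D)}$. Products and compositions of elements of $V_s$ are understood pointwise in $\overline\D$. We have $V_2=H^{1/2}(\T)$ and $H^1(\T)\subset V_4\subset V_r\subset C(\overline\D)$. Since $r'>3/2$, the space $V_{r'}$ embeds compactly in $L^3(\T)$ and in $L^3(\D)$.

A prime on a function denotes the counterclockwise derivative on $\T$. The operator $\Lambda$ is the Dirichlet-to-Neumann map of the Laplacian, and $\nabla^\perp h=(\partial_2h,-\partial_1h)$. For $h,\zeta\in H^1(\D)$,
\begin{equation}\label{green}
\langle h',\zeta\rangle=\int_\D\nabla^\perp h\cdot\nabla\zeta,\qquad\text{and}\qquad\langle\Lambda h,\zeta\rangle=\int_\D\nabla h\cdot\nabla\zeta\quad\text{if $h$ is harmonic}.
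\end{equation}
\end{notation}

We use two standard facts about the traction problem, which is an elliptic boundary value problem; see \cite[Chapter XX]{Hor}, and \cite{Tan} for the impedance matrix.

First, local regularity holds up to $\Sigma$, with the corresponding estimates. Near a point of $\Sigma$ where $\ell$ vanishes, $A^{-1}\ell$ is smooth. Near a point where $\ell$ is an $L^2$ body force, it is of class $H^2$.

Second, $N\lambda=(A^{-1}\lambda)|_\Sigma$, acting on forces compactly supported in $\Sigma$, is a classical pseudodifferential operator of order $-1$. In arc length, its principal symbol is the inverse of the impedance matrix $\mathcal Z(x,\xi)$. To define this matrix, freeze $\mathbb C$ at $x$ and take the tangent half-plane to be $\{x_2>0\}$. A decaying solution $e^{i\xi x_1}V(x_2)$ then has traction $e^{i\xi x_1}\mathcal Z(x,\xi)V(0)$. The matrix $\mathcal Z$ is Hermitian, positive definite and positively homogeneous of degree one, and $\mathcal Z(x,-\xi)=\overline{\mathcal Z(x,\xi)}$.

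Splitting a surface force with a cut-off, we deduce from these two facts that
\begin{equation}\label{H1}
\|A^{-1}\ell\|_{H^1(\Gamma_C)}\le C\big(\|f\|_{L^2(\Omega)}+\|\tau\|_{L^2(\partial\Omega)}\big)\quad\text{if}\quad\ell(v)=\int_\Omega f\cdot v+\int_{\partial\Omega}\tau\cdot v .
\end{equation}

\begin{lemma}\label{red}
For a suitable orientation of the circles, there is an isomorphism $Z:H^{1/2}(\T)^2\to H^{-1/2}(\T)^2$ with the following properties.
\begin{enumerate}
\item[(a)] $Z^{-1}\lambda=\chi N\lambda$ if $\lambda$ is supported in $\Gamma_C$.
\item[(b)] $\langle Zy,y\rangle\ge c\|y\|_{V_2}^2$.
\item[(c)] $Z=Z_1+K$, where $K$ is bounded on $L^2(\T)^2$ and, for $y=(S,W)$,
\[
Z_1y=\big(a_{11}\Lambda S+a_{12}\Lambda W+\gamma W',\ \ a_{12}\Lambda S+a_{22}\Lambda W-\gamma S'\big).
\]
The coefficients are real and smooth on $\overline\D$, and satisfy there
\begin{equation}\label{coef}
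a_{11}>0,\qquad\gamma>0,\qquad b:=\frac{a_{11}a_{22}-a_{12}^2-\gamma^2}{\gamma}>0 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We first check that $\mathcal Z=\mathcal Z(x,1)$ is not real. Let $M_{jl}$ be the matrix $(\mathbb C_{ijkl})_{i,k}$. By translation invariance, decaying solutions satisfy $iM_{21}V+M_{22}\partial_2V=-\mathcal ZV$ for all $x_2\ge0$. Inserting this in the equilibrium equation gives the known Riccati identity \cite{FM}
\[
M_{11}=(\mathcal Z-iM_{12})M_{22}^{-1}(\mathcal Z+iM_{21}).
\]
If $\mathcal Z$ were real, $M_{11}-M_{12}M_{22}^{-1}M_{21}=\mathcal ZM_{22}^{-1}\mathcal Z$ would be invertible. But the rotation $(-x_2,x_1)$ is stress free, so $M_{11}e_2=M_{12}e_1$ and $M_{21}e_2=M_{22}e_1$. Hence this matrix annihilates $e_2$, a contradiction.

Thus the imaginary part of the principal symbol of $N$ at $\xi=1$ is a nonzero multiple of $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, with constant sign on each component of $\Sigma$. On each circle, let $N_0$ be the Fourier multiplier $(1+|n|)^{-1}(I\pm\frac i2\operatorname{sgn}(n)J)$ with that same sign. Put
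\[
\tilde N=\chi N\chi+(1-\chi)N_0(1-\chi).
\]
Its principal symbol is Hermitian, positive definite and nowhere real. By coercivity of $A^{-1}$ and the trace theorem,
\[
\langle\lambda,\tilde N\lambda\rangle\ge c\|\chi\lambda\|^2_{H^{-1/2}}+c\|(1-\chi)\lambda\|^2_{H^{-1/2}}\ge c\|\lambda\|^2_{H^{-1/2}} .
\]
So $Z=\tilde N^{-1}$ exists, satisfies (a) and (b), and is a classical pseudodifferential operator of order one. Its principal symbol has the form $(a_{jl})|\xi|+i\gamma J\xi$, and is positive definite with $\gamma\ne0$. Reversing the orientation of a circle changes the sign of $\gamma$. This gives (c) on $\T$. The conditions \eqref{coef} say that $\gamma>0$ and that $(a_{jl})+i\gamma J$ is positive definite. They are convex, so harmonic extension of the coefficients preserves them.
\end{proof}

\subsection{Construction of the weight}\label{sec:weight}

Put $s_0=4r/(r-2)>12$, and let $0<\alpha\le1/s_0$. We denote by $\mathcal G_\alpha$ the set of holomorphic functions
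\[
G=\omega+i\tw=e^{\rho+i\vartheta}\quad\text{on }\D
\]
such that $\vartheta\in H^1(\T)$, $|\vartheta|\le\alpha$, and $\rho=0$ at the centre of each disc. For such $G$, the functions $\rho,\omega,\tw$ belong to $H^1(\T)$, and $\omega>0$. The Cauchy--Riemann equations give
\begin{equation}\label{CR}
\nabla\omega=\omega\,(\nabla^\perp\vartheta-\tan\vartheta\,\nabla\vartheta),\qquad\omega'=-\omega\,(\Lambda\vartheta+\tan\vartheta\;\vartheta').
\end{equation}
Moreover $|G|^{\pm s_0}\le2\operatorname{Re}G^{\pm s_0}$. By the mean value property, the right side has mean at most $2$ on each concentric circle. Hence, with $C$ independent of $\alpha$ and $G$,
\begin{equation}\label{wb}
|\tw|\le2\alpha\omega,\qquad|\nabla\omega|=|\nabla\tw|\le2\omega|\nabla\vartheta|,\qquad\|\omega^{\pm1}\|_{L^{s_0}(\T)}+\|\omega^{\pm1}\|_{L^{s_0}(\D)}\le C .
\end{equation}

The essential point of the next lemma is that \eqref{hardy} involves neither the size of $m$ nor the regularity of $\psi$ in its constant.

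\begin{lemma}\label{weight}
Let $0\le m\in C(\T)$, and let $\psi\in V_r$ satisfy $|\psi|\le\alpha$. There is $G\in\mathcal G_\alpha$ such that
\begin{gather}
\omega'=m\,(\tw-\psi\omega)\quad\text{on }\T,\label{adj}\\
\int_\D|\nabla\vartheta|^2+\int_\T m(\tan\vartheta-\psi)^2\le4\int_\D|\nabla\psi|^2,\label{en}\\
\int_\D\omega W^2|\nabla\vartheta|^2\le16\alpha^2\Big(\int_\D\omega|\nabla W|^2+\int_\T m\,\omega W^2\Big)\qquad\forall W\in V_r.\label{hardy}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{CR}, condition \eqref{adj} is the nonlocal Burgers equation
\begin{equation}\label{burg}
\Lambda\vartheta+\tan\vartheta\;\vartheta'+m(\tan\vartheta-\psi)=0 .
\end{equation}

\paragraph{Existence.}
Write $\beta(x)=\tan T_\alpha(x)$. Given $\bar\vartheta\in C(\T)$, consider the linear equation
\[
(\Lambda+1)\vartheta+\beta(\bar\vartheta)\,\vartheta'=T_\alpha(\bar\vartheta)-m\big(\beta(\bar\vartheta)-\psi\big).
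\]
We have $|\beta|\le\frac12$ and $\|\vartheta'\|_{L^2}\le\|(\Lambda+1)\vartheta\|_{L^2}$. A Neumann series gives a unique solution in $H^1(\T)$. It depends continuously on $\bar\vartheta$, and its norm is bounded independently of $\bar\vartheta$. By Schauder's theorem in $C(\T)$ there is a fixed point $\vartheta=\bar\vartheta$.

Test its equation with $(\vartheta-\alpha)_+$. The term containing $\Lambda$ is nonnegative by \eqref{green}. The term containing $\vartheta'$ is the integral of a derivative and vanishes. Therefore
\[
\int_\T(\vartheta-\alpha)_+^2+\int_\T m(\tan\alpha-\psi)(\vartheta-\alpha)_+\le0,
\]
and $\vartheta\le\alpha$. In the same way $\vartheta\ge-\alpha$. So the truncations are inactive and \eqref{burg} holds. Extend $\vartheta$ harmonically, and take for $\rho$ the function vanishing at the centres such that $\rho+i\vartheta$ is holomorphic.

\paragraph{Estimates.}
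Let $\Xi=\nabla\vartheta+\tan\vartheta\,\nabla^\perp\vartheta$. Applying \eqref{green} to $\vartheta$ and to $-\log\cos\vartheta$, we rewrite \eqref{burg} as
\[
\int_\D\Xi\cdot\nabla\zeta+\int_\T m(\tan\vartheta-\psi)\zeta=0\qquad\forall\zeta\in H^1(\D).
\]
Note that $\Xi\cdot\nabla\vartheta=|\nabla\vartheta|^2$ and $|\Xi|\le2|\nabla\vartheta|$. Also $\Xi\cdot\nabla\omega=0$ by \eqref{CR}. The choice $\zeta=\vartheta-\arctan\psi$ gives
\[
\int_\D|\nabla\vartheta|^2+\frac12\int_\T m(\tan\vartheta-\psi)^2\le2\int_\D|\nabla\vartheta||\nabla\psi| .
\]
The choice $\zeta=\vartheta\,\omega W^2$ gives
\[
\int_\D\omega W^2|\nabla\vartheta|^2\le4\alpha\int_\D\omega|W||\nabla\vartheta||\nabla W|+3\alpha^2\int_\T m\,\omega W^2 .
\]
Young's inequality yields \eqref{en} and \eqref{hardy}.
\end{proof}

\subsection{The weighted energy estimate}\label{sec:energy}

\begin{notation}
For $y=(S,W)\in V_2^2$ and $G\in\mathcal G_\alpha$, put
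\begin{gather*}
e(y)=\nabla S\cdot\nabla(a_{11}S+a_{12}W)+\nabla W\cdot\nabla(a_{12}S+a_{22}W)+\nabla^\perp W\cdot\nabla(\gamma S)-\nabla^\perp S\cdot\nabla(\gamma W),\\
\mathcal B_\omega(y)=\int_\D\omega\,e(y)+\int_\T\omega\,y\cdot Ky,\qquad E_\omega(y)=\int_\D\omega\,(|\nabla y|^2+|y|^2).
\end{gather*}
\end{notation}
By \eqref{green}, $\mathcal B_1(y)=\langle Zy,y\rangle$. By H\"older's inequality and \eqref{wb},
\begin{equation}\label{Er}
\|y\|_{L^3(\T)}^2\le C\|y\|^2_{V_{r'}}\le CE_\omega(y).
\end{equation}

\begin{lemma}\label{coer}
There exist $\alpha_1,c_1>0$ such that $\mathcal B_\omega(y)\ge c_1E_\omega(y)$ for all $G\in\mathcal G_{\alpha_1}$ and $y\in V_2^2$.
\end{lemma}

\begin{proof}
Write $e(y)=e_0(\nabla y)+e_1(\nabla y,y)$, where $e_1$ is bilinear with bounded coefficients and
\[
e_0(\nabla y)=a_{11}|\nabla S|^2+2\nabla S\cdot(a_{12}\nabla W+\gamma\nabla^\perp W)+a_{22}|\nabla W|^2 .
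\]
The vector in parentheses has length $(a_{12}^2+\gamma^2)^{1/2}|\nabla W|$. So the quadratic form $e_0$ is uniformly positive definite, by \eqref{coef}.

If the lemma fails, there are $\alpha_n\to0$, $G_n\in\mathcal G_{\alpha_n}$ and $y_n$ with $E_{\omega_n}(y_n)=1$ and $\limsup\mathcal B_{\omega_n}(y_n)\le0$. Since $\|\rho_n\|_{L^2(\T)}\le\|\vartheta_n\|_{L^2(\T)}\to0$, the weights tend to $1$ in measure on $\T$ and locally uniformly in $\D$. By \eqref{wb}, they tend to $1$ in $L^6(\T)$ and in $L^6(\D)$.

By \eqref{Er}, we may assume that $y_n\to y$ weakly in $V_{r'}^2$, strongly in $L^3(\T)$ and $L^3(\D)$, and locally smoothly in $\D$. The fields $\xi_n=\omega_n^{1/2}\nabla y_n$ are bounded in $L^2(\D)$, so they converge weakly in $L^2$ to $\nabla y$. In particular $y\in V_2^2$. Also $\omega_n^{1/2}y_n\to y$ in $L^2(\D)$. It follows that
\[
\mathcal B_{\omega_n}(y_n)=\int_\D e_0(\xi_n-\nabla y)+\langle Zy,y\rangle+o(1).
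\]
By Lemma~\ref{red}(b), $y=0$ and $\xi_n\to0$ in $L^2$. This contradicts $E_{\omega_n}(y_n)=1$.
\end{proof}

We now introduce the test function. For $G\in\mathcal G_\alpha$ and $y=(S,W)\in V_r^2$, set
\begin{equation}\label{test}
z=(z_1,z_2)=\Big(\omega+\frac{a_{12}}{\gamma}\tw,\ -\frac{a_{11}}{\gamma}\tw\Big),\qquad v=Sz+(0,\omega W).
\end{equation}
When the coefficients are constant, $Z_1z=(0,b\,\omega')$, so that $z$ is a displacement without tangential traction. This is why, in the next lemma, $\nabla\omega$ is always multiplied by $W$. Such terms can be controlled by \eqref{hardy}.

\begin{lemma}\label{ident}
With $C$ independent of $\alpha$, $G$ and $y$,
\[
\Big|\langle Z_1y,v\rangle-\int_\D\omega\,e(y)-\int_\T b\,\omega'SW\Big|\le C\int_\D\big(|\tw||\nabla y|+|W||\nabla\omega|\big)\big(|\nabla y|+|y|\big).
\]
\end{lemma}

\begin{proof}
Both sides are continuous on $V_r^2$, so we may assume that $y$ is smooth. For a harmonic function $h$, the fields
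\[
\mathcal X_h=\omega\nabla h+\tw\nabla^\perp h,\qquad\mathcal Y_h=\omega\nabla^\perp h-\tw\nabla h
\]
are divergence free. Indeed, viewed as complex functions, they are the conjugates of the holomorphic functions $G(\partial_1h-i\partial_2h)$ and $iG(\partial_1h-i\partial_2h)$. Their normal traces are $\omega\Lambda h+\tw h'$ and $\omega h'-\tw\Lambda h$.

Since $\gamma+b=(a_{11}a_{22}-a_{12}^2)/\gamma$, we have on $\T$
\begin{align*}
z\cdot Z_1y&=a_{11}\omega\Lambda S+\big(a_{12}\omega-(\gamma+b)\tw\big)\Lambda W+(\gamma\omega+a_{12}\tw)W'+a_{11}\tw S'\\
&=a_{11}(\omega\Lambda S+\tw S')+a_{12}(\omega\Lambda W+\tw W')+(\gamma+b)(\omega W'-\tw\Lambda W)-b(\omega W)'+b\,\omega'W .
\end{align*}
Multiply by $S$ and integrate. The divergence theorem and \eqref{green} give
\begin{multline*}
\int_\T S\,z\cdot Z_1y-\int_\T b\,\omega'SW\\
=\int_\D\mathcal X_S\cdot\nabla(a_{11}S)+\mathcal X_W\cdot\nabla(a_{12}S)+\mathcal Y_W\cdot\nabla\big((\gamma+b)S\big)-\nabla^\perp(\omega W)\cdot\nabla(bS).
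\end{multline*}
For the other part of $v$, \eqref{green} gives
\[
\int_\T\omega W\,(Z_1y)_2=\int_\D\nabla S\cdot\nabla(a_{12}\omega W)+\nabla W\cdot\nabla(a_{22}\omega W)-\nabla^\perp S\cdot\nabla(\gamma\omega W).
\]
Add these identities and expand the right sides. The terms with the undifferentiated factor $\omega$ add up to $\omega\,e(y)$. Each of the others contains $\tw\nabla y$ or $W\nabla\omega$, multiplied by a quantity bounded by $C(|\nabla y|+|y|)$.
\end{proof}

\begin{prop}\label{key}
There exists $\F_0\in(0,\F_1]$ with the following property. Let $y=(S,W)\in V_r^2$ and $k\in L^2(\T)^2$. Let $\lambda=(Q,P)$ be a pair of finite measures on $\T$ with $|Q|+|P|\in V_{r'}^*$. Assume that
\[
Zy+\lambda=k,\qquad WP\ge0,\qquad S(\phi P-Q)\le\nu,
\]
where $\phi\in V_r$, $|\phi|\le\F_0$, and $\nu$ is a nonnegative finite measure. Then
\[
\|y\|_{V_{r'}}^2\le C\|k\|^2_{L^2(\T)}+C\min\Big\{\|\nu\|_{L^2(\T)},\ (1+\|\phi\|_{V_2})\,\|\nu\|_{V_{r'}^*}\Big\}.
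\]
\end{prop}

\begin{proof}
We shall fix $\alpha\le\alpha_1$ small at the end of the proof; the constants $C$ do not depend on it. In particular we may assume $0\le z_1\le2\omega$. Given $\alpha$, we take $\F_0$ so small that
\[
\tfrac12a_{11}\le a_{11}-a_{12}\phi\le2a_{11},\qquad\psi:=\frac{\gamma\phi}{a_{11}-a_{12}\phi}\in[-\alpha,\alpha]\quad\text{on }\T .
\]
Then $\psi\in V_r$ and $\|\psi\|_{V_2}\le C(1+\|\phi\|_{V_2})$. Below, $o(1)$ refers to $j\to\infty$ with $y$, $\lambda$ and $\phi$ fixed.

\paragraph{Approximation of the contact law.}
We approximate the relation $WP\ge0$ by a relation $P=\mu W$ with $\mu\ge0$ bounded. Let $P_j$ and $M_j$ be the convolutions of $P$ and $|P|$ with a nonnegative mollifier supported in $[-1/j,1/j]$. Both measures belong to $V_{r'}^*$, because $\||\zeta|\|_{V_{r'}}\le C\|\zeta\|_{V_{r'}}$. Rotations are isometries of $V_{r'}^*$, and trigonometric polynomials are dense in it by reflexivity. Hence
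\begin{equation}\label{moll}
P_j\to P,\qquad M_j\to|P|\qquad\text{strongly in }V_{r'}^* .
\end{equation}
Choose $\delta_j>0$, with $\delta_j\to0$, larger than the modulus of continuity of $W$ at $1/j$. Put
\[
\mu_j=\frac{M_j}{|W|+\delta_j}.
\]
The condition $WP\ge0$ implies $|W|P=W|P|$. Therefore $\big||W|P_j-WM_j\big|\le2\delta_jM_j$. Since $|P_j|\le M_j$, we obtain
\begin{equation}\label{mu}
|P_j-\mu_jW|\le3\delta_j\mu_j,\qquad\delta_j\mu_j\le M_j,\qquad\mu_jW^2\le|W|M_j .
\end{equation}

\paragraph{Choice of the weights.}
Apply Lemma~\ref{weight} to $\psi$ and $m_j=\mu_j(a_{11}-a_{12}\phi)/(\gamma b)$. Note that $c\mu_j\le m_j\le C\mu_j$. We obtain $G_j\in\mathcal G_\alpha$, and define $z^j,v^j$ by \eqref{test}. Put $D_j=z^j_2+\phi z^j_1$. On $\T$, by \eqref{adj},
\begin{equation}\label{D}
D_j=-\frac{a_{11}-a_{12}\phi}{\gamma}\,(\tw_j-\psi\omega_j),\qquad b\,\omega_j'=-\mu_jD_j .
\end{equation}
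We have $1/r'=1/2+2/s_0$. Thus \eqref{wb}, \eqref{en} and H\"older's inequality give
\begin{equation}\label{omr}
\|\omega_j\|_{L^2(\T)}\le C,\qquad\|\omega_j\|_{V_{r'}}\le C(1+\|\phi\|_{V_2}).
\end{equation}
The functions $SD_j$, $\omega_j^2$ and $\omega_j|W|$, together with their gradients, are bounded pointwise by a fixed multiple of
\[
(1+\omega_j^2)(1+|\nabla y|+|\nabla\phi|+|\nabla\vartheta_j|).
\]
For the same reasons, their traces are therefore bounded in $V_{r'}$ uniformly in $j$.

By \eqref{moll}, it follows that $\langle P-P_j,SD_j\rangle\to0$ and that $\int_\T M_j\omega_j^2$ is bounded. By \eqref{mu}, \eqref{D} and \eqref{en},
\[
\int_\T|P_j-\mu_jW||D_j|\le C\delta_j^{1/2}\Big(\int_\T M_j\omega_j^2\Big)^{1/2}\Big(\int_\T m_j(\tan\vartheta_j-\psi)^2\Big)^{1/2}\longrightarrow0 .
\]
Together with the second identity in \eqref{D}, this proves the cancellation
\begin{equation}\label{cancel}
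\int_\T SD_j\,dP+\int_\T b\,\omega_j'SW=o(1).
\end{equation}

Put $E_j=E_{\omega_j}(y)$ and $\Pi_j=\int_\T\omega_jW\,dP=\int_\T\omega_j|W|\,d|P|\ge0$. By \eqref{mu} and \eqref{moll}, $\int_\T\mu_j\omega_jW^2\le\Pi_j+o(1)$. Hence \eqref{hardy} gives
\begin{equation}\label{hardy2}
\int_\D\omega_jW^2|\nabla\vartheta_j|^2\le C\alpha^2(E_j+\Pi_j)+o(1).
\end{equation}

\paragraph{Energy estimate.}
Test the equation $Z_1y+Ky+\lambda=k$ with $v^j$. The contact forces contribute
\[
\langle\lambda,v^j\rangle=\int_\T z^j_1S\,d(Q-\phi P)+\int_\T SD_j\,dP+\Pi_j\ \ge\ -2\int_\T\omega_j\,d\nu+\int_\T SD_j\,dP+\Pi_j .
\]
By Lemma~\ref{ident}, \eqref{wb}, \eqref{hardy2} and Young's inequality,
\[
\langle Z_1y,v^j\rangle\ge\int_\D\omega_j\,e(y)+\int_\T b\,\omega_j'SW-C\alpha(E_j+\Pi_j)-o(1).
\]
Finally, $|v^j-\omega_jy|\le C\alpha\,\omega_j|y|$, and $\|\omega_jy\|_{L^2(\T)}\le CE_j^{1/2}$ by \eqref{wb} and \eqref{Er}. So
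\[
\int_\T Ky\cdot v^j\ge\int_\T\omega_j\,y\cdot Ky-C\alpha E_j,\qquad\int_\T k\cdot v^j\le C\|k\|_{L^2}E_j^{1/2}.
\]
Adding up, and using \eqref{cancel} and Lemma~\ref{coer}, we find
\[
c_1E_j+\Pi_j\le C\alpha(E_j+\Pi_j)+C\|k\|_{L^2}E_j^{1/2}+2\int_\T\omega_j\,d\nu+o(1).
\]
Fix $\alpha$ with $C\alpha\le\frac12\min(c_1,1)$. Then $E_j\le C\|k\|^2_{L^2}+C\int_\T\omega_j\,d\nu+o(1)$, and the result follows from \eqref{Er} and \eqref{omr}.
\end{proof}

\subsection{Uniqueness and stability}

From now on $\F\le\F_0$.

\begin{prop}\label{comp}
Let $U,U^0\in X$ and $P,Q\in H^{1/2}(\Gamma_C)^*$ satisfy $U^0|_{\Gamma_C}\in H^1(\Gamma_C)^2$ and
\[
a(U-U^0,v)+\langle P,v_\nn\rangle+\langle Q,v_\tn\rangle=0\qquad\forall v\in X .
\]
Assume one of the following.
\begin{enumerate}
\item[(a)] $P,Q\in L^2(\Gamma_C)$, and $U_\nn P\ge0$, $U_\tn Q\ge-\F_0|U_\tn||P|$ almost everywhere.
\item[(b)] $(U,P,Q)$ is the difference of two solutions $(u_i,p_i,q_i)$ of $(\mathcal P_0)$, for two loads which are regular near $\Gamma_C$.
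\end{enumerate}
Then $\|U-U^0\|_{1,r'}\le C\|U^0\|_{H^1(\Gamma_C)}$.
\end{prop}

\begin{proof}
Put $\lambda=(Q,P)$. In both cases $|Q|+|P|\in V_{r'}^*$. In case (b) this follows from \eqref{loc} and $|Q|,|P|\le p_1+p_2$. Extend $U^0|_{\Gamma_C}$ to $h\in H^1(\T)^2$ with comparable norm, and set
\[
y=(S,W)=h-Z^{-1}\lambda,\qquad k=Zh .
\]
Then $Zy+\lambda=k$ and $\|k\|_{L^2}\le C\|U^0\|_{H^1(\Gamma_C)}$. By Lemma~\ref{red}(a), $y=(U_\tn,U_\nn)$ on $\Gamma_C$. By the linear case of Lemma~\ref{reg}, $y\in V_r^2$. We claim that
\begin{equation}\label{claim}
\|y\|_{V_{r'}}\le C\|k\|_{L^2}.
\end{equation}

\paragraph{Case (a).}
The function $\phi_0=-\F_0\operatorname{sgn}(SP)$ satisfies $S(\phi_0P-Q)\le0$. Apply Proposition~\ref{key} to mollifications $\phi_n$ of $\phi_0$, with $\nu_n=|S||P||\phi_n-\phi_0|$. By dominated convergence $\nu_n\to0$ in $L^2$, and \eqref{claim} follows.

\paragraph{Case (b).}
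By \eqref{loc}, the $u_i$ are continuous on $\Gamma_C$. So \eqref{sig} and \eqref{coul} give the identities of measures $u_{i,\nn}\,p_i=0$ and $u_{i,\tn}\,q_i=\F|u_{i,\tn}|\,p_i$. Extend $u_{2,\tn}|_{\Gamma_C}$ to a function $s\in V_r$, and put $H=|s+S|-|s|$. Then $H\in W^{1,r}(\D)$, $|H|\le|S|$, and $H=|u_{1,\tn}|-|u_{2,\tn}|$ on $\Gamma_C$. Using $u_{i,\nn}\le0$ and $|q_i|\le\F p_i$, we obtain
\[
WP\ge0,\qquad SQ\ge\F HP .
\]
Extend $\F$ to a Lipschitz function from $\overline\D$ to $[0,\F_0]$. For $\eta>0$, let
\[
\phi_\eta=\frac{\F HS}{S^2+\eta^2}\in W^{1,r}(\D).
\]
Then $|\phi_\eta|\le\F_0$, and
\[
S(\phi_\eta P-Q)\le-\frac{\F H\eta^2}{S^2+\eta^2}\,P\le\eta|P|,\qquad
\eta|\nabla\phi_\eta|\le\eta|\nabla\F|+\frac{\eta|S|}{S^2+\eta^2}\big(|\nabla H|+|\nabla S|\big).
\]
The last fraction is at most $\frac12$ and tends to zero at every point as $\eta\to0$. By dominated convergence, the traces satisfy $\eta\|\phi_\eta\|_{V_2}\to0$. Proposition~\ref{key} with $\nu=\eta|P|$ now gives \eqref{claim} in the limit.

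\paragraph{Conclusion.}
By \eqref{green}, $\|Zy\|_{V_r^*}\le C\|y\|_{V_{r'}}$. Hence $\|\lambda\|_{V_r^*}\le C\|k\|_{L^2}$. Since $U-U^0=-A^{-1}\lambda$, the result follows from \eqref{dual}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Existence and regularity are Lemmas~\ref{exist} and~\ref{reg}. Let $u_\varepsilon,\bar u_\varepsilon$ be any solutions for two sets of data. Denote by $\hat d$ the lifting of $d=g-\bar g$, and put
\[
U=u_\varepsilon-\bar u_\varepsilon-\hat d,\qquad U^0=A^{-1}(L-\bar L)-\hat d .
\]
Proposition~\ref{comp} applies, through (a) if $\varepsilon>0$ and through (b) if $\varepsilon=0$. With \eqref{H1}, it gives (ii), and in particular uniqueness. Uniqueness and Lemma~\ref{exist} give (iii).
\end{proof}

\begin{remark}
The proof of (i) and (iii) applies to every load with $\|L\|_{-1,r}<\infty$. It therefore covers the incremental problem, where $u_\tn$ is replaced in \eqref{coul} by $u_\tn-w_\tn$ for a given $w\in W^{1,r}(\Omega)^2$: one subtracts a lifting of $g\,\nn+w_\tn\tn$. The solution again belongs to $W^{1,r}$. So, from an initial state in $W^{1,r}$, the implicit time discretization of quasi-static contact has exactly one solution for every time step. This says nothing about uniqueness in continuous time, for which see the counterexample in \cite{Bal}.
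\end{remark}

\section{Shape optimization}

\subsection{Derivatives}

We restore the gap $g$. For a small field $\theta\in C^1_b(\R^2)^2$, let $\Omega_\theta=(\mathrm{Id}+\theta)(\Omega)$, the parts of the boundary being transported as well. The norm $\|\theta\|$ is that of $W^{1,\infty}$.

\begin{hypothesis}\label{A}
The tensor $\mathbb C$ is of class $C^1_b$ on $\R^2$, $f\in H^1(\R^2)^2$ and $\tau\in H^2(\R^2)^2$. In a neighbourhood of $\Gamma_C$, the functions $g$ and $\F$ are of class $C^1$, and $0\le\F\le\F_0$, where $\F_0$ is the threshold of Theorem~\ref{main} for $\Omega$.
\end{hypothesis}

Composition with $\mathrm{Id}+\theta$ turns the elasticity operator and the load on $\Omega_\theta$ into $A_\theta\in\mathcal L(X,X^*)$ and $L_\theta\in X^*$. These are $C^1$ functions of $\theta$ near $0$. So is the boundary Jacobian, whose derivative at $0$ is $\operatorname{div}_\Gamma\theta$; see \cite{SZ,HP}. We write $A'[\theta]$ and $L'[\theta]$ for the derivatives at $0$.

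We denote by $u_\varepsilon^\theta\in X$ a solution on $\Omega_\theta$ composed with $\mathrm{Id}+\theta$. For $\varepsilon>0$ one exists, by the fixed point argument of Lemma~\ref{exist}. Subtracting a lifting of the gap and testing with the solution shows that all the $u_\varepsilon^\theta$ are bounded in $X$, uniformly in $\varepsilon\ge0$ and in small $\theta$.

\subsection{Shape sensitivity analysis of the penalty formulation}\label{sec:pen}

Fix $\varepsilon>0$, and let $\mathbf R(x,u)=p\,\nn+q\,\tn$ be the force defined pointwise by \eqref{pen}. It is built from $C^1$ maps, maxima and minima. So it has directional derivatives $d\mathbf R(x,u;\theta,w)$, and near $\Gamma_C$
\begin{equation}\label{Rlip}
|\mathbf R(x,u)-\mathbf R(\bar x,\bar u)|\le C_\varepsilon\big(|u-\bar u|+(1+|u|)|x-\bar x|\big).
\end{equation}
Unlike the Tresca force of \cite{CD}, it is not monotone in $u$. Proposition~\ref{comp} replaces monotonicity, under a condition on $\F$ which does not involve $\varepsilon$.

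\begin{theo}\label{shapepen}
Under Assumption~\ref{A}, let $\varepsilon>0$ and $\theta\in C^1_b(\R^2)^2$. For any choice of solutions on $\Omega_{t\theta}$, the quotients $(u_\varepsilon^{t\theta}-u_\varepsilon)/t$ converge strongly in $X$ as $t\searrow0$. The limit is the unique $\dot u\in X$ such that, for all $v\in X$,
\begin{equation}\label{mat}
a(\dot u,v)+\int_{\Gamma_C}d\mathbf R(x,u_\varepsilon;\theta,\dot u)\cdot v=\langle L'[\theta]-A'[\theta]u_\varepsilon,v\rangle-\int_{\Gamma_C}\operatorname{div}_\Gamma\theta\;\mathbf R(x,u_\varepsilon)\cdot v .
\end{equation}
If the set
\[
\{u_{\varepsilon,\nn}=g\}\cup\{u_{\varepsilon,\nn}>g,\ |u_{\varepsilon,\tn}|=\F\,(u_{\varepsilon,\nn}-g)\}
\]
has measure zero in $\Gamma_C$, then $\theta\mapsto\dot u$ is linear and continuous.
\end{theo}

\begin{proof}
Let $\langle B(u),v\rangle=\int_{\Gamma_C}\mathbf R(x,u)\cdot v$. We first show that, for all $u_1,u_2\in X$,
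\begin{equation}\label{bilip}
\|u_1-u_2\|_X\le C_\varepsilon\|\ell\|_{X^*},\qquad\text{where }\ell=(A+B)(u_1)-(A+B)(u_2).
\end{equation}
Put $w=u_1-A^{-1}\ell$. Then $(A+B)(w)-(A+B)(u_2)=B(w)-B(u_1)$. This is a surface force whose norm in $L^2(\Gamma_C)$ is at most $C_\varepsilon\|\ell\|_{X^*}$. Proposition~\ref{comp}(a) and \eqref{H1} bound $\|w-u_2\|_{1,r'}$, hence $\|u_1-u_2\|_{L^2(\Gamma_C)}$, by $C_\varepsilon\|\ell\|_{X^*}$. The equation $A(u_1-u_2)=\ell-B(u_1)+B(u_2)$ then gives \eqref{bilip}.

By \eqref{Rlip} and the transported equation, $\|(A+B)(u_\varepsilon^{t\theta})-L\|_{X^*}=O(t\|\theta\|)$. So the quotients are $O(\|\theta\|)$ in $X$. Along a subsequence they converge to some $\dot u$, weakly in $X$ and strongly in $L^2(\Gamma_C)$. By \eqref{Rlip} and dominated convergence,
\[
t^{-1}\big(\mathbf R(x+t\theta,u_\varepsilon^{t\theta})-\mathbf R(x,u_\varepsilon)\big)\longrightarrow d\mathbf R(x,u_\varepsilon;\theta,\dot u)\quad\text{in }L^2(\Gamma_C).
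\]
Subtract the equations at $t$ and at $0$, and divide by $t$. The image of the quotient under $A$ then converges strongly in $X^*$. This gives \eqref{mat} and strong convergence along the subsequence.

Let $w_1,w_2$ solve \eqref{mat}. The states $u_\varepsilon+tw_1$ and $u_\varepsilon+tw_2$, with their forces evaluated at the point $x+t\theta$, satisfy \eqref{cone} in the frame at that point. Divide by $t^2$ and let $t\to0$. We find that $w_1-w_2$ and the difference of the corresponding $d\mathbf R$ satisfy Proposition~\ref{comp}(a) with $U^0=0$. Hence $w_1=w_2$, and the whole family of quotients converges.

Outside the set in the statement, $\mathbf R$ is differentiable at $(x,u_\varepsilon(x))$. If that set is null, \eqref{mat} is linear in $(\theta,\dot u)$. Continuity follows from the bound on the quotients.
\end{proof}

\subsection{The exact problem and a general criterion}

Fix an open neighbourhood $\mathcal O$ of $\Gamma_C$. Let $\Theta$ be the space of fields in $C^1_b(\R^2)^2$ which vanish on $\mathcal O$.

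\begin{theo}\label{shapeex}
Under Assumption~\ref{A}, there exist $\delta,C_*>0$, depending on the data and on $\mathcal O$ but not on $\varepsilon\ge0$, with the following property. For $\theta\in\Theta$ with $\|\theta\|<\delta$, the problem on $\Omega_\theta$ has exactly one solution, and $u_\varepsilon^\theta\to u_0^\theta$ in $X$ as $\varepsilon\to0$. For two such fields,
\[
\|u_\varepsilon^{\theta_1}-u_\varepsilon^{\theta_2}\|_{1,r'}\le C_*\|\theta_1-\theta_2\| .
\]
\end{theo}

\begin{proof}
Fix $\zeta\in C_c^\infty(\mathcal O)$ equal to $1$ near $\Gamma_C$. The field $u_\varepsilon^\theta$ solves $(\mathcal P_\varepsilon)$ on $\Omega$ for the load $L_\theta-(A_\theta-A)u_\varepsilon^\theta$, which coincides with $L$ in $\mathcal O$. So \eqref{loc} holds after subtracting $\hat g$. The proof of Lemma~\ref{exist}, with $A_\theta$ in place of $A$, then gives existence and convergence along subsequences.

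Let $u_1,u_2$ be any transported solutions for $\theta_1,\theta_2$, and put $U=u_1-u_2$. The difference of their loads is
\[
\ell=L_{\theta_1}-L_{\theta_2}-(A_{\theta_1}-A_{\theta_2})u_2-(A_{\theta_1}-A)\big((1-\zeta)U\big).
\]
It vanishes in $\mathcal O$. By local regularity, $\|A^{-1}\ell\|_{H^1(\Gamma_C)}\le C_*\|\ell\|_{X^*}$. Proposition~\ref{comp} gives $\|U\|_{1,r'}\le C_*\|\ell\|_{X^*}$.

Test the equation of $U$ with $(1-\zeta)^2U$. The contact terms vanish, and we get
\[
\|(1-\zeta)U\|_X\le C_*\big(\|\ell\|_{X^*}+\|U\|_{L^2(\Omega)}\big)\le C_*\|\ell\|_{X^*}.
\]
Consequently $\|\ell\|_{X^*}\le C_*\|\theta_1-\theta_2\|+C_*\delta\|\ell\|_{X^*}$. For small $\delta$ this proves the Lipschitz bound. Taking $\theta_1=\theta_2$ gives uniqueness, hence convergence of the whole family.
\end{proof}

Let $j,k:\R^2\to\R$ have Lipschitz gradients, and consider the criterion
\[
\mathcal J_\varepsilon(\theta)=\int_{\Omega_\theta}j\big(u_\varepsilon(\Omega_\theta)\big)+\int_{\partial\Omega_\theta}k\big(u_\varepsilon(\Omega_\theta)\big),\qquad\varepsilon\ge0 .
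\]

\begin{cor}
Under Assumption~\ref{A}, let $\mathcal U$ be the open ball of radius $\delta$ in a finite-dimensional subspace of $\Theta$. The exact criterion $\mathcal J_0$ is Lipschitz on $\mathcal U$, and so differentiable almost everywhere. As $\varepsilon\to0$, $\mathcal J_\varepsilon\to\mathcal J_0$ uniformly on $\mathcal U$, and $\nabla\mathcal J_\varepsilon\to\nabla\mathcal J_0$ weakly-$*$ in $L^\infty(\mathcal U)$.
\end{cor}

\begin{proof}
The space $W^{1,r'}(\Omega)$ embeds in $L^2(\Omega)$ and has traces in $L^2(\partial\Omega)$. After a change of variables, Theorem~\ref{shapeex} shows that the $\mathcal J_\varepsilon$ have a common Lipschitz constant and converge pointwise. The convergence is therefore uniform. The gradients exist almost everywhere by Rademacher's theorem. They are bounded and converge as distributions.
\end{proof}

\section{Conclusion}

For a planar elastic body with a smooth contact zone, the static Signorini--Coulomb problem is well posed below a friction threshold which does not depend on the loads. The penalty formulation shares this threshold and the stability constant. As a consequence, the shape derivatives obtained in \cite{CD} for Tresca friction have counterparts for Coulomb friction, under a condition that is independent of the penalty parameter.

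Some restriction on the coefficient is necessary in general \cite{Hild}. Our threshold is not explicit, because Lemma~\ref{coer} is proved by compactness. The construction of the weight is specific to two dimensions. For the exact problem, we proved Lipschitz dependence on the shape only for deformations that fix a neighbourhood of the contact zone. Deformations of that zone, and directional differentiability at every shape, are not treated here.

\end{document}
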